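\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,booktabs}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\newtheorem{cor}[Th]{Corollary}
\numberwithin{equation}{section}

\newcommand{\om}{\Omega}
\newcommand{\od}{\Omega^\delta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
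\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Dimers in arbitrary simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly random domino tilings of simply connected domains, with no assumption on the microscopic structure of the boundary or on the boundary heights. We prove that in the liquid region the fluctuations of the height function converge to the Gaussian Free Field with Dirichlet boundary conditions, in the complex structure defined by the limit shape. This is the Kenyon--Okounkov conjecture for such tilings. It was known for special boundaries, among them the Temperleyan ones of Kenyon and the piecewise Temperleyan ones of Russkikh.

We also find the asymptotics of the coupling function, and the local statistics at every liquid point. No boundary value problem is solved. The boundary enters through a sign property of the commutator of the Kasteleyn matrix with a lattice translation, which holds in every simply connected domain.
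\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Dimer model.}
Take a large simply connected domain made of lattice squares, choose one of its domino tilings uniformly at random, and encode the tiling by its height function. Cohn, Kenyon and Propp~\cite{CKP} proved that the rescaled height function is close to a deterministic \emph{limit shape}, whatever the boundary is. The known results on fluctuations are much less general.

Kenyon~\cite{K00,K01} proved that in Temperleyan domains the fluctuations converge to the Gaussian Free Field (GFF). Russkikh extended this to piecewise Temperleyan domains~\cite{R18} and to hedgehog domains~\cite{R21}. These proofs go through the inverse Kasteleyn matrix, or \emph{coupling function}. In each case the boundary is designed so that the coupling function solves a discrete boundary value problem whose limit can be identified. The approach through spanning trees~\cite{BLR,BL} also needs a special boundary.

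\bigskip

\noindent{\bf General boundary conditions.}
Kenyon and Okounkov~\cite{KO} conjectured that for any boundary the fluctuations in the liquid region converge to the GFF, in a complex structure determined by the limit shape. For dominoes with frozen regions this is known in exactly solvable cases, such as the Aztec diamond and its rectangular versions~\cite{CJY,BK}. More is known for lozenge tilings, see~\cite{K08,P,BGG}; recently Huang~\cite{H} treated simply connected polygons whose sides cycle through the three lattice directions, under non-degeneracy assumptions. Chelkak, Laslier and Russkikh~\cite{CLR1,CLR2} gave general criteria for convergence, whose hypotheses have to be verified in each case. The general conjecture is described as open in~\cite{CD,GZ}. Chelkak and Deiman~\cite{CD} point out that convergence was not known even for domains composed of $2\times2$ blocks, where the limit shape is flat.

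\bigskip

\noindent{\bf Main results.}
We prove the conjecture for uniform domino tilings of simply connected domains. We rotate the lattice so that the black squares are centered at the points of $\Z^2$, and normalize the height function so that its slopes fill the square $[-\frac12,\frac12]^2$, see Section~\ref{s:height}.

Let $\om$ be a bounded simply connected domain. Let $\od$, $\delta\to0$, be tileable discrete domains, and let $h^\delta$ be the height function of a uniform tiling of $\od$. We say that $\od$ \emph{approximate} $\om$ if the sets $\delta\od$ are uniformly bounded and converge to $\om$ in the Carath\'eodory sense: each compact subset of $\om$ eventually lies in $\delta\od$, and each point of $\partial\om$ is a limit of points of $\delta\partial\od$. They have \emph{limit shape} $\hh$ if $\delta\,\E h^\delta(\cdot/\delta)\to\hh$ locally uniformly in $\om$. By compactness, every uniformly bounded sequence of rescaled domains containing a fixed disc has a subsequence with these properties. In the setting of~\cite{CKP}, $\hh$ is the entropy maximizer.

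The \emph{liquid region} $\LL$ is the set of points of $\om$ where $\hh$ is differentiable and $\nabla\hh\in(-\frac12,\frac12)^2$. At such a point there is a unique $z$ in the upper half-plane $\HH$ such that
\begin{equation}\label{slope}
\nabla\hh=\Big(\frac{\arg z}\pi-\frac12,\ \frac{\arg w}\pi-\frac12\Big),\qquad\text{where } w=\frac{1+z}{1-z}.
\end{equation}
Put $\gamma=2z/(1-z^2)=\frac12(w-w^{-1})\in\HH$. A function $\phi$ on $\LL$ is called \emph{holomorphic} if $\partial_y\phi=\gamma\,\partial_x\phi$. This is the complex structure of~\cite{KO}. For a test function $\psi$ put
\[
\langle h^\delta,\psi\rangle=\frac{\delta^2}2\sum_f\psi(\delta f)\big(h^\delta(f)-\E h^\delta(f)\big),
\]
where $f$ runs over the corners of the squares.

\begin{Th}\label{main}
Let $\od$ approximate $\om$ and have limit shape $\hh$. Then $\LL$ is open, $z$ is smooth, and every component of $\LL$ admits a holomorphic bijection $\phi$ onto $\HH$. Put
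\[
G(p,q)=-\frac1{2\pi^2}\log\left|\frac{\phi(p)-\phi(q)}{\phi(p)-\overline{\phi(q)}}\right|
\]
if $p,q$ lie in the same component, and $G(p,q)=0$ otherwise. For every $\psi\in C_c^\infty(\LL)$, the variable $\langle h^\delta,\psi\rangle$ converges in distribution to a centered Gaussian of variance $\iint\psi(p)G(p,q)\psi(q)\,dp\,dq$, and the variances converge as well.
\end{Th}

So the limit consists of independent Dirichlet GFFs, one in each component of $\LL$. The flat case, stated as an expectation for bounded boundary heights in~\cite{R18}, reads as follows.

\begin{cor}\label{flat}
Let $\od$ approximate $\om$, and let the boundary heights be $o(1/\delta)$. Then the conclusion of Theorem~\ref{main} holds with $\LL=\om$ and the usual complex structure. This applies in particular to domains composed of blocks of the $2\times2$ grid.
\end{cor}

The coupling function has no limit in this generality, but it has one up to a gauge (for a precise statement, see Proposition~\ref{pole} and Theorem~\ref{kernel}).

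\begin{Th}\label{main2}
In the setting of Theorem~\ref{main}, the tiling near any $p\in\LL$ converges locally to the ergodic Gibbs measure of slope $\nabla\hh(p)$. At macroscopic distances inside a component of $\LL$, the coupling function is asymptotically a sum of four Cauchy kernels in $\phi$ and $\bar\phi$, each multiplied by a function of the black vertex and a function of the white vertex.
\end{Th}

The first assertion was conjectured in~\cite{CKP}. For lozenge tilings it is a theorem of Aggarwal~\cite{A}.

The proof has three parts. First, we construct a real solution of the Kasteleyn equation that has no zeros in a combinatorial sense, and show that its sign changes follow the limit shape. A regularity theorem then shows that it is locally a plane wave, and we use it as a gauge. Second, the commutator of the Kasteleyn matrix with a translation glues two copies of the domain into a Kasteleyn graph on the sphere. This yields a discrete Schwarz--Pick inequality and an energy bound valid up to the boundary. Together they force the ratio of two columns of the coupling function to converge to a uniformizing map. Third, the same commutator shows that column sums of the covariance are convex, which rules out a random additive constant in the limit.

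Several tools are adapted from earlier work. The functions $\Psi$ of Section~\ref{s:reg} are t-holomorphic functions in the sense of~\cite{CLR1}, and their images are akin to the T-graphs of~\cite{KS}. Gauges built from solutions with boundary sources appear in~\cite{KLRR,CLR2}. The count of sign changes in Lemma~\ref{count} goes back to Cauchy's rigidity theorem, and Lemma~\ref{roots} is a relative of the Harnack property of~\cite{KOS}. Proposition~\ref{improve} follows the improvement of flatness scheme, as in~\cite{S}. Lemma~\ref{maxcov} is a version of Russkikh's maximum principle~\cite[Section~3.2]{R18}, and the passage from Cauchy kernels to the GFF is Kenyon's~\cite{K01}.

\bigskip

\noindent{\bf Organization of the paper.}
Section~\ref{s:def} contains definitions and the count of zeros. Section~\ref{s:reg} develops the regularity theory, which is applied to the coupling function in Section~\ref{s:int}. Section~\ref{s:bdry} deals with the boundary and completes the proof of Theorem~\ref{main2}. Theorem~\ref{main} and Corollary~\ref{flat} are proved in Section~\ref{s:gff}.

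\section{Definitions and basic facts}\label{s:def}

\subsection{Height function and variational principle}\label{s:height}
Black squares $u$ are centered at $\Z^2$ and white squares $v$ at $(\Z+\frac12)^2$. We write $\ee_1,\ee_2$ for the unit vectors and $v_-=v-(\frac12,\frac12)$. The squares are the vertices of a graph in which squares with a common side are adjacent. The \emph{faces} of this graph are the corners of the squares, that is, the midpoints of the edges of $\Z^2$. A face is \emph{horizontal} if its black vertices are $u$ and $u+\ee_1$.

A \emph{contour} is a simple closed path along the sides of the squares. A \emph{discrete domain} is the region bounded by a contour; we identify it with the induced graph. If two squares of a domain share only a corner, they have a common neighbor in the domain. A \emph{boundary vertex} is a vertex of the outer face of the graph. A \emph{box} $B_R$ is an $\ell^1$-ball of radius $R+O(1)$ bounded by a contour.

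The height function of a matching lives on the faces. It changes by $\one_e-\frac14$ when one crosses an edge $e$ with its black vertex on the right, where $\one_e$ indicates that $e$ is a dimer. On any plane bipartite graph the height functions form a distributive lattice. Hence the random height function is monotone in the boundary values and satisfies the FKG inequality.

Call a Lipschitz function \emph{admissible} if its gradient lies in $[-\frac12,\frac12]^2$.

\begin{Th}[\cite{CKP}; for uniqueness see also {\cite[Proposition~4.5]{DS}}]\label{VP}
Let $Q$ be a simple polygon. Every admissible function on $Q$ is a uniform limit of rescaled height functions. There is an upper semicontinuous functional $\Ent(g)=\int_Q\mathrm{ent}(\nabla g)$, with $\mathrm{ent}$ concave, which has a unique maximizer among the admissible functions with given boundary values. If tileable regions approximate $Q$ and their rescaled boundary heights converge to those of an admissible $g$, then the number of rescaled height functions within $\eps$ of $g$ is $\exp(\delta^{-2}(\Ent(g)+o(1)))$ as $\delta\to0$ and then $\eps\to0$.
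\end{Th}

\subsection{Kasteleyn weights and plane waves}
Put $K(v,u)=-1$ if $u-v=(-\frac12,\frac12)$, and $K(v,u)=1$ for the other edges. A function $F$ on black vertices is a \emph{solution} in a region if $KF=0$ there, that is,
\begin{equation}\label{eq}
F(u)+F(u+\ee_1)+F(u+\ee_1+\ee_2)-F(u+\ee_2)=0 .
\end{equation}
The translation $\tau F(u)=F(u+\ee_1)$ preserves this equation. For $z\in\HH$ and $w$ as in~\eqref{slope}, the \emph{plane wave} $E_z(x,y)=z^xw^y$ is a solution.

The coupling function $K^{-1}(u,v)$ is the inverse of the restriction of $K$ to $\od$. We write $F_v=K^{-1}(\cdot,v)$ and extend it by zero outside $\od$. By~\cite{K97}, distinct edges $e_i=u_iv_i$ are all dimers with probability
\begin{equation}\label{det}
\det\big[K(e_i)K^{-1}(u_i,v_j)\big].
\end{equation}
The same formula defines the ergodic Gibbs measure of slope~\eqref{slope} if $K^{-1}$ is replaced by
\[
K_z^{-1}(v_-+(m,n),v)=\frac1{(2\pi i)^2}\oint_{|s|=|z|}\oint_{|t|=|w|}\frac{s^mt^n}{1+s-t+st}\frac{dt}t\frac{ds}s,
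\]
see~\cite{KOS}. Taking a residue and integrating by parts (cf.~\cite[Section~4]{KOS}) gives, for $u-v=(x,y)\to\infty$,
\begin{equation}\label{Kz}
K_z^{-1}(u,v)=\re\frac{(1+o(1))\,E_z(u-v_-)}{\pi i(1+z)(x+\gamma y)} .
\end{equation}

\subsection{Counting zeros}
Consider a finite connected bipartite graph on the sphere, possibly with multiple edges, with nonzero real weights $K(e)$. The \emph{sign} of a face with boundary walk of length $2k$ is the sign of $(-1)^k\prod K(e)$, the product being taken along the walk. We call the graph a \emph{Kasteleyn graph} if it has a perfect matching and all faces have sign $-1$. By Euler's formula it suffices to check all faces but one. Euler's formula also shows that a simply connected face of a subgraph has sign $-1$ if it contains an even number of vertices. In a Kasteleyn graph all terms of $\det K$ have the same sign~\cite{Kas}. The graph $\od$ is a Kasteleyn graph.

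Let $F$ be a real function on the black vertices, and put $p_e=K(e)F(u)$ for $e=uv$. Let $S$ be a set of white vertices outside which $KF=0$. A \emph{zero} of $F$ is a white vertex $v\notin S$ around which the nonzero numbers $p_e$ change sign at least four times. A corner at $v\notin S$ between consecutive edges $e,e'$ is \emph{marked} if $p_ep_{e'}>0$.

\begin{lemma}\label{count}
In a Kasteleyn graph, let $F\not\equiv0$. Suppose that $S$ is divided into groups, each lying on one face, and that $m$ of the groups have odd size. Then $F$ has at most $\frac12(|S|+m-2)$ zeros, and every face has at most $|S|+m-1$ marked corners.
\end{lemma}

\begin{proof}
Let $\GG_0$ be the subgraph spanned by the support of $F$ and its neighbors outside $S$. If it has $B$ black vertices, $W$ white vertices, $E$ edges and $c$ components, then it has $E-B-W+1+c$ faces, of which at most $c-1$ are not simply connected. For a face $D$ of $\GG_0$, let $n_D$ be the number of black vertices inside $D$ minus the number of white vertices inside $D$ that are not in $S$. All neighbors of the latter lie inside $D$. Since there is a perfect matching, $n_D\ge0$. Also $\sum_Dn_D=|S|-B+W$.

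Call $D$ \emph{regular} if it is simply connected, $n_D=0$, and it contains an even number of points of $S$. There are at least
\begin{equation}\label{regular}
E-B-W+2-\textstyle\sum_Dn_D-m=E-2W+2-|S|-m
\end{equation}
regular faces. A regular face has sign $-1$, so the product of $-p_{e'}/p_e$ over its white corners is negative, and one of these corners is marked. On the other hand, $\GG_0$ has $E$ white corners. At least two are unmarked at each white vertex, and at least four at each zero. Both claims follow.
\end{proof}

\begin{lemma}\label{roots}
In a Kasteleyn graph, fix a dual path between two faces. For a perfect matching $M$, let $X(M)$ be the number of dimers that the path crosses with the black vertex on the left, minus the number it crosses with the black vertex on the right. Then $\sum_Mt^{X(M)}\prod_{e\in M}|K(e)|\ne0$ for all complex $t\notin(-\infty,0]$.
\end{lemma}

\begin{proof}
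Up to sign, the sum is the determinant of the matrix obtained by multiplying the weights of the crossed edges by $t^{\pm1}$. Suppose this matrix has a null vector $F\neq0$, and repeat the previous proof with $S=\varnothing$. Give each white corner of $\GG_0$ the cost $|\arg(-p_{e'}/p_e)|\in[0,\pi]$. Around a white vertex the $p_e$ are the sides of a closed polygon, whose exterior angles sum to at least $2\pi$. So the total cost is at most $\pi(E-2W)$. Around a regular face the product of $-p_{e'}/p_e$ is negative, except for at most two faces where it is a negative multiple of $t^{\pm1}$. By~\eqref{regular} the total cost is at least $\pi(E-2W+2)-2|\arg t|$. Hence $t<0$.
\end{proof}

Put a black vertex $u_*$ in the outer face of $\od$ and join it to every white corner of that face. This \emph{fan} cuts the outer face into quadrilaterals. Choose one of them, the \emph{gap}, and put in it a white vertex $v_*$ joined to $u_*$. Give the new edges generic absolute values, and signs that produce a Kasteleyn graph. Let $F_*$ be the column of its inverse matrix indexed by $v_*$.

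\begin{lemma}\label{Fstar}
\emph{(i)} $F_*$ is a solution away from the boundary, vanishes nowhere, and has no zeros.

\emph{(ii)} Let $v$ be a non-boundary white vertex. Then $F_v$ is a limit of nowhere vanishing functions $\widetilde F_v$ without zeros, such that $K\widetilde F_v=\one_v$ away from the boundary, $K(v,u)\widetilde F_v(u)>0$ for $u\sim v$, and each linear combination of $\widetilde F_v$ and $F_*$ has at most two zeros.
\end{lemma}

\begin{proof}
The restriction of a plane wave to $\od$ is a combination of the $F_v$ with $v$ on the boundary. So these functions do not all vanish at any one vertex. On $\od$ the function $F_*$ is a generic combination of them, and hence vanishes nowhere. It has no zeros by Lemma~\ref{count}.

No finitely supported function satisfies $KF=\one_v$ on the whole lattice, because the Laurent polynomial $1+s-t+st$ is not invertible. Hence $F_v(u_0)\ne0$ for some boundary vertex $u_0$. Move the gap to a quadrilateral containing $u_0$. This changes the signs of the fan on one arc and gives a new function $F_*'$. Join $v_*$ to $u_0$ by an edge of small weight and suitable sign. In the resulting Kasteleyn graph, the column indexed by $v$ is $\widetilde F_v=F_v+\eps F'_*$ with small $\eps\ne0$. It has no zeros by Lemma~\ref{count}, and the numbers $K(v,u)\widetilde F_v(u)$ are probabilities. For the last claim, split the fan into two fans over the two arcs, each with its own pendant white vertex, and use Lemma~\ref{count} with $|S|\le3$.
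\end{proof}

\section{Solutions without zeros}\label{s:reg}

\subsection{Frames and tiles}
A \emph{frame} is a complex solution $\cE$ with the following property. If $u_1,\dots,u_4$ are the neighbors of a white vertex $v$ in counterclockwise order and $p_j=K(v,u_j)\cE(u_j)$, then all the ratios $p_{j+1}/p_j$ lie in a fixed compact subset of $\HH$. Constants below depend on this subset. Plane waves are frames, since for them $(p_j)$ is proportional to $(1,z,zw,-w)$.

Given a frame and a real solution $F$, define a complex function $\Psi$ on the faces by
\[
F(u)=\re\big(\Psi(f)\cE(u)\big)\qquad\text{for both black vertices $u$ of $f$},
\]
and extend it linearly to the sides of the squares. It maps the boundary of a black square $u$ into the line $\{\xi:\re(\xi\cE(u))=F(u)\}$. We write $\Psi(u)$ for the value at the face $u+\frac12\ee_1$. In the frame $E_z$,
\begin{equation}\label{amp}
\Psi(u)E_z(u)=\frac{(\tau-\bar z)F(u)}{i\im z},
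\end{equation}
and there is a similar formula on vertical faces. The \emph{tile} of a white vertex $v$ is
\[
T_v=\{\xi\in\mathbb C:\ F-\re(\xi\cE)\text{ has a zero at }v\}.
\]
We call $F$ \emph{zero-free} in a box if, for every $v$ in it, $0$ is not in the convex hull of the four values of $\Psi$ around $v$. Then $\log\Psi$ has a single-valued branch, and we put $\vartheta=\im\log\Psi$. By part~(i) of the next lemma, a nowhere vanishing solution without zeros is zero-free, and the notion does not depend on the frame.

\begin{lemma}\label{tiles}
\emph{(i)} Either $T_v$ is empty and $\Psi$ is constant around $v$, or $T_v$ is an open convex quadrilateral whose vertices are the four values of $\Psi$ around $v$, in counterclockwise order. Up to similarity these quadrilaterals form a precompact family of non-degenerate ones.

\emph{(ii)} The values of $\Psi$ inside a contour lie in the convex hull of its values on the contour. If $F$ is zero-free, the same holds for $\log\Psi$.

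\emph{(iii)} Let $F$ be zero-free and nowhere vanishing. Along a segment of a row or a column of $\Z^2$, the number of sign changes of $F$ is $\pi^{-1}$ times the increment of $\vartheta+\arg\cE$, up to $O(1)$. Here $\arg\cE$ increases by an amount in $(0,\pi)$ at each step to the right or up.
\end{lemma}

\begin{proof}
(i) In the three-dimensional space of real vectors $(q_1,\dots,q_4)$ with zero sum, the vectors with $q_1,q_3\ge0\ge q_2,q_4$ form a cone over a quadrilateral. On its extreme rays two consecutive entries vanish. Since $p_1,\dots,p_4$ turn once around the origin, the plane $\{(\re\xi p_j)_j\}$ meets the cone only at $0$. So any other parallel plane cuts the cone, or its opposite, in a quadrilateral, and all these quadrilaterals are homothetic. The orientation depends continuously on $(p_j)$. For $(p_j)=(1,i,-1,-i)$ and $(q_j)=(1,-1,1,-1)$ the vertices are $1+i,-1+i,-1-i,1-i$.

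(ii) By (i), the winding number of the image of the contour around a generic point is the number of tiles inside the contour that contain this point. So these tiles lie in the convex hull. A face inside is joined to the contour by sides of white squares, so its value is a value on the contour or a vertex of a tile. For $\log\Psi$, use the sets $\log T_v$.

(iii) As $f$ goes around $u$, the angle $\vartheta(f)+\arg\cE(u)$ stays in one component of $\R\setminus(\frac\pi2+\pi\Z)$, and its cosine has the sign of $F(u)$. It increases by less than $\pi$ when $u$ is replaced by the next black vertex of $f$.
\end{proof}

\subsection{An energy estimate}
We will often use the following consequence of the Cauchy--Schwarz inequality. If $d\ge0$ is a function on the sides of the squares and $1\le r\le R/2$, then some concentric contour between $\partial B_r$ and $\partial B_R$ satisfies
\begin{equation}\label{CL}
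\Big(\sum_{\text{contour}}d\Big)^2\le\frac C{\log(R/r)}\sum_{B_R}d^2 .
\end{equation}
For a zero-free solution, let $\ell_v$ be the oscillation of $\log\xi$ on $T_v$, and put $\ell_v=0$ if $T_v$ is empty.

\begin{lemma}\label{energy}
Let $F$ be zero-free in $B_{2R}$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\osc_{B_{2R}}\vartheta\le A$;
\item[(b)] $\re\cE$ vanishes nowhere, $F-t\re\cE$ has at most two zeros for each $t\in\R$, and $A=5\pi$.
\end{enumerate}
If $A/R$ is small enough, then $\sum_{v\in B_R}\min(\ell_v,\ell_v^2)\le CA^2$.
\end{lemma}

\begin{proof}
For generic $t>0$, cut the circle $|\xi|=t$ by each tile and orient the resulting arcs counterclockwise. Each tile gives at most four arcs. The sides of the tiles around a black vertex form a closed path in a line. So at each generic point of this line, as many of their arcs begin as end. Pairing them, we arrange the arcs in chains along which $\vartheta$ increases continuously. A chain cannot close up, so it ends at $\partial B_{2R}$. Its total angle is at most $A$. In case~(b) this is because each of the points $\pm t$ lies in at most two tiles.

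A chain that visits a tile of $B_R$ has at least $cR$ arcs. At least half of them have angle at most $\alpha=2A/(cR)$; call such arcs \emph{short}. If $n(t)$ is the number of short arcs, there are at most $Cn(t)/R$ such chains. So the total angle of the arcs in the tiles of $B_R$ is at most $CAn(t)/R$.

Suppose that $T_v$ contains a short arc. If its ends lie on the same side of $T_v$, then the line of this side is at distance $t(1+O(\alpha))$ from $0$. Otherwise, by Lemma~\ref{tiles}(i), some vertex of $T_v$ has modulus $t(1+O(\alpha))$. So for a given $v$ this happens for a set of $\log t$ of measure $O(\alpha)$. Therefore
\[
\sum_{v\in B_R}\int_{T_v}\frac{d^2\xi}{|\xi|^2}\le\frac{CA}R\int n(t)\frac{dt}t\le\frac{CA}R\cdot R^2\alpha\le CA^2 .
\]
Finally, each integral on the left is at least $c\min(\ell_v,\ell_v^2)$. Indeed, let $\kappa$ be the ratio of the diameter of $T_v$ to its distance from $0$. If $\kappa\le1$, then $\ell_v\asymp\kappa$ and the integral is $\asymp\kappa^2$. Otherwise both are $\asymp1+\log\kappa$.
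\end{proof}

\begin{cor}\label{harnack}
Let $R$ be large enough.

\emph{(i)} In case \emph{(b)} of Lemma~\ref{energy}, $\osc_{B_{R/2}}\log\Psi\le C$.

\emph{(ii)} If $F$ is any real solution with $|\Psi|\le1$ in $B_{2R}$, then $\sum_{B_R}|\nabla\Psi|^2\le C$ and $\osc_{B_r}\Psi\le C(\log\frac Rr)^{-1/2}$ for $1\le r\le R/2$.
\end{cor}

\begin{proof}
In (i) we get $\sum\ell_v^2\le C$; apply~\eqref{CL} and Lemma~\ref{tiles}(ii). In (ii), use case~(a) for $F+2\re\cE$ and argue in the same way.
\end{proof}

Write $\vartheta_z$ for $\vartheta$ in the frame $E_z$. A solution is \emph{$(z,\eps)$-flat} in $B_R$ if it is zero-free there and $\osc_{B_R}\vartheta_z\le\eps R$.

\begin{prop}\label{improve}
For $z$ in a compact subset of $\HH$ there are $\eps_0,\theta\in(0,1)$ and $R_0,C$ with the following property. If $\eps\le\eps_0$, $R\ge R_0$ and $F$ is $(z,\eps)$-flat in $B_R$, then it is $(z',\eps/2)$-flat in $B_{\theta R}$ for some $z'$ with $|z'-z|\le C\eps$.
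\end{prop}

\begin{proof}
It suffices to consider a sequence with $\eps\to0$, $R\to\infty$ and $z$ converging, provided that $\theta$ and $C$ do not depend on the sequence. By Lemma~\ref{energy}, in $B_{R/2}$ we have $\sum\min(\ell_v,\ell_v^2)\le C\eps^2R^2$, and hence $\sum\ell_v\le C\eps R^2$. So, after subtracting constants, the functions $(\eps R)^{-1}\log\Psi(R\,\cdot)$ converge in $L^1_{\rm loc}$ along a subsequence to some $\lambda$. The increments of $\vartheta_z$ are at most $\min(\pi,\ell_v)$, so $\sum|\nabla\vartheta_z|^2\le C\eps^2R^2$. By~\eqref{CL} and Lemma~\ref{tiles}(ii), the imaginary parts converge locally uniformly.

By~\eqref{amp}, $\Psi E_z$ is a solution. So $\sum p_j\Psi(u_j)=0$ around each $v$, where $(p_j)=(1,z,zw,-w)$. As $\sum p_j=0$, this gives
\[
\Big|\sum p_j\log\Psi(u_j)\Big|\le C\min(\ell,\ell^2),\qquad\ell=\ell_v+\ell_{v+\ee_1}.
\]
The difference operator on the left approximates
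\begin{equation}\label{CR}
(z+zw)\partial_x+(zw-w)\partial_y=-(1+z)(\partial_y-\gamma\partial_x),
\end{equation}
and after rescaling the right side is $O(\eps)$ in $L^1$. Thus $\lambda$ is a holomorphic function of $x+\gamma y$ with $\osc\im\lambda\le1$. By Taylor's formula, there is a linear function $L$ of slope $O(\eps)$ such that $\osc_{B_{\theta R}}(\vartheta_z-L)\le C\theta^2\eps R$ eventually. Fix $\theta$ with $C\theta\le\frac14$. Choose $z'$ with $(\arg z',\arg w')=(\arg z,\arg w)+\nabla L$. By~\eqref{amp}, $\vartheta_{z'}=\vartheta_z-L+\mathrm{const}+O(\eps)$, and the claim follows.
\end{proof}

\subsection{The signs of $F_*$ and the limit shape}
From now on, $\od$ are as in Theorem~\ref{main}. Let $\delta u\to p\in\om$, and let $v$ be a boundary white vertex such that $\od\setminus\{u,v\}$ has a perfect matching. The height function $\tilde h$ of a uniform matching of this graph has monodromy $\pm1$ around $u$. We fix a branch by cutting horizontally from $u$ to the boundary, so that the boundary values differ from those of $h^\delta$ by $O(1)$.

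\begin{lemma}\label{LD}
For every $\eps>0$, the probability that $\delta\tilde h$ next to $u$ differs from $\hh(p)$ by more than $\eps$ is at most $\exp(-c\delta^{-2})$ for small $\delta$.
\end{lemma}

\begin{proof}
Take a simple polygon $Q\Subset\om$ with $p$ in its interior and with $\partial Q$ within $\eta$ of $\partial\om$. Height functions are Lipschitz, so on $\partial Q$ both $\delta h^\delta$ and $\delta\tilde h$ are always within $C\eta$ of $\hh$. Let $g$ maximize $\Ent$ in $Q$ with boundary values $\hh$. Monotonicity and Theorem~\ref{VP}, applied to $h^\delta$, give $|g-\hh|\le C\eta$.

There are height functions $\tilde g^\delta$ in $Q$, with $u$ unmatched, such that $\delta\tilde g^\delta\to g$. To construct them, take an ordinary height function approximating $g$ and multiply it by $1-\eta'$. Move each value towards the value next to $u$ by $\eta'/\delta$, stopping if it gets there. The result is the height function of a fractional matching that gives each edge mass at least $\eta'/4$, and mass exactly $\frac14$ within distance $c\eta'/\delta$ of $u$. Subtract the unit electric current from $u$ to infinity, read from black to white. This current equals $\frac14$ on the edges at $u$, is bounded by $\frac14$, and decays like the inverse distance. So for small $\delta$ we get a fractional matching that misses $u$, and the heights have changed by $o(1/\delta)$. Round each height down to the nearest allowed value; this preserves the integer bounds on increments. Finally let $\eta'\to0$ slowly.

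Consider the uniform measure in $Q$ with $u$ unmatched and boundary values $\tilde g^\delta$. Fixing the heights along the horizontal line through $u$ cuts $Q$ into polygons to which Theorem~\ref{VP} applies, and there are $e^{O(1/\delta)}$ ways to do so. The choice $\tilde g^\delta$ gives at least $\exp(\delta^{-2}(\Ent(g)-o(1)))$ configurations. By compactness, semicontinuity and uniqueness, at most $\exp(\delta^{-2}(\Ent(g)-c))$ configurations are farther than $\eta$ from $g$. By monotonicity, $\delta\tilde h$ can be coupled to stay within $C\eta$ of a sample of this measure. Take $\eta$ small.
\end{proof}

\begin{prop}\label{signs}
Let $u'=u+n\ee_j$, $n\ge0$, where the segment $[\delta u,\delta u']$ lies in a fixed compact subset of $\om$. The number of sign changes of $F_*$ from $u$ to $u'$ is $\delta^{-1}(\hh(\delta u')-\hh(\delta u))+\frac n2+o(\delta^{-1})$, uniformly.
\end{prop}

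\begin{proof}
Take $j=1$. Let $\GG$ be $\od$ together with the fan, without $v_*$. Consider the dual path that starts at the face $u+\frac12\ee_1$, runs left just above the row of $u$ to the boundary, and then crosses the fan to the gap. Let $P_u(t)$ be the weighted generating function of the corresponding count $X$ over the matchings of $\GG\setminus u$. Up to $O(1)$, the count $X$ is the height next to $u$, minus the boundary height where the path leaves $\od$, plus half of the horizontal distance between these places.

Let first $u'=u+\ee_1$. Put a new white vertex in the face between $u$ and $u'$ and join it to them with weights $a,a'>0$. The lower half of this face has sign $-1$, while the upper half and the gap have sign $+1$. Changing the signs of the edges crossed by the path gives a Kasteleyn graph. So before the change the determinant is $\pm(aP_u(-1)+a'P_{u'}(-1))$. Expanding along the new row, we see that it is also a fixed nonzero multiple of $aF_*(u)+a'F_*(u')$. Thus $Y=P_{u'}/P_u$ satisfies $Y(-1)=F_*(u')/F_*(u)$.

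Apply Lemma~\ref{roots} to the paths starting from the upper and from the lower half of the face. It shows that $aP_u+a'P_{u'}$ and $atP_u+a'P_{u'}$ have no roots outside $(-\infty,0]$. By Hurwitz's theorem neither have $P_u$ and $P_{u'}$. Hence for $t=e^{is}$, $0\le s<\pi$, the continuous branches of $\arg Y$ and $\arg Y-s$ stay in $(-\pi,\pi)$, so that $\arg Y(-1)\in\{0,\pi\}$. Write
\[
P_u(t)=P_u(1)\,t^m\prod_k(1-\pi_k+\pi_kt),\qquad \nu(u)=m+\#\{k:\pi_k>\tfrac12\},
\]
with $\pi_k\in(0,1)$. Then $\arg Y(-1)=\pi(\nu(u')-\nu(u))$. So $\nu(u')-\nu(u)$ is the number of sign changes of $F_*$, for neighbors and hence for any $n$.

It remains to estimate $\nu(u)$. The measure on matchings of $\GG\setminus u$ is a mixture of the measures of Lemma~\ref{LD}, and $X=O(1/\delta)$. So that lemma gives $\E X$ up to $o(1/\delta)$, and tilting the measure by $2^X$ changes $\E X$ by $o(1/\delta)$. This change equals $\sum_k\pi_k(1-\pi_k)/(1+\pi_k)$, which is at least $\frac14\sum_k\min(\pi_k,1-\pi_k)\ge\frac14|\nu(u)-\E X|$. This proves the claim for rows. For columns, use the path that runs down just left of the column.
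\end{proof}

\subsection{Holomorphic limits}
For $\delta u\in\LL$ and $z=z(\delta u)$ put $\cA(u)=(\tau-\bar z)F_*(u)/(i\im z)$. Then $F_*=\re\cA$ and $\tau F_*=\re(z\cA)$.

\begin{prop}\label{wave}
\emph{(i)} Suppose that in a disc of radius $r$ in $\om$ the function $\hh$ is within $\eps r$ of an affine function whose slope lies in a given compact subset of $(-\frac12,\frac12)^2$. If $\eps$ is small enough, then the center of the disc is an interior point of $\LL$. In particular $\LL$ is open.

\emph{(ii)} For each $k\in\Z^2$ we have $\cA(u+k)/\cA(u)=E_{z(\delta u)}(k)+o(1)$, locally uniformly in $\LL$. The function $z$ is smooth and holomorphic.
\end{prop}

\begin{proof}
Let $z_0$ correspond to the slope. By Proposition~\ref{signs} and Lemma~\ref{tiles}(iii), for small $\delta$ the function $F_*$ is $(z_0,C\eps)$-flat in a box of size $R\asymp r/\delta$ around any point near the center. Iterating Proposition~\ref{improve}, it is $(z_k,C2^{-k}\eps)$-flat in $B_{\theta^kR}$, with $|z_{k+1}-z_k|\le C2^{-k}\eps$, as long as $\theta^kR\ge R_0$. Let $\delta\to0$ with $k$ fixed and use Proposition~\ref{signs} again. We find that $\hh$ is $C^{1,\alpha}$ near the center for some $\alpha>0$, with slope within $C\eps$ of the given one. This proves~(i).

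Now stop the iteration at a large fixed scale. The flatness there tends to $0$ with $\delta$. By Lemma~\ref{energy}, on bounded sets $F_*$ is the real part of a multiple of $E_{z_k}$, up to a relative error $o(1)$, and $|z_k-z_0|\le C\eps$. Near a point of $\LL$ we can take $\eps$ arbitrarily small, which gives the first claim of~(ii). Consequently, up to constants, $\delta\log\cA$ converges locally to a $C^{1,\alpha}$ function with gradient $(\log z,\log w)$. The relation between $z$ and $w$ is an elliptic first order equation for this function, so the function is smooth. The identity $\partial_y\log z=\partial_x\log w$ says that $z$ is holomorphic.
\end{proof}

By~(ii), $\cE_*=F_*-i\tau F_*$ is a frame on compact subsets of $\LL$: locally it is close to the image of a plane wave under an orientation preserving real linear map. For a real solution $F$, take $\Psi$ in this frame and put
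\[
\rho=\re\Psi+z\im\Psi,\qquad\text{so that}\qquad F(u)=\re\big(\rho(u)\cA(u)\big).
\]
The map $\Psi\mapsto\rho$ preserves orientation.

\begin{prop}\label{compact}
Let $F^\delta$ be real solutions in $U/\delta$, where $U\subset\LL$ is open, and let $\rho^\delta(\cdot/\delta)$ be locally uniformly bounded. Then a subsequence of $\rho^\delta(\cdot/\delta)$ converges locally uniformly to a holomorphic function. The same holds at any scale $1\ll R\ll1/\delta$ around a point $q\in\LL$, with $z$ replaced by the constant $z(q)$.
\end{prop}

\begin{proof}
By Corollary~\ref{harnack}(ii), along a subsequence $\Psi=a+ib$ converges locally uniformly and weakly in $H^1_{\rm loc}$. Fix $v$, and put $z=z(\delta v)$ and $\Phi=(\tau-\bar z)F_*$. The functions $\Phi$, $\tau\Phi$ and $(\tau-\bar z)F=a\Phi+b\,\tau\Phi$ are solutions. Hence
\[
\sum_{u\sim v}K(v,u)\big[(a(u)-a(v_-))\Phi(u)+(b(u)-b(v_-))\tau\Phi(u)\big]=0 .
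\]
Divide by $\Phi(v_-)$ and use Proposition~\ref{wave}(ii) and~\eqref{CR}. In the limit, $(\partial_y-\gamma\partial_x)a+z(\partial_y-\gamma\partial_x)b=0$. Since $z$ is holomorphic, so is $a+zb$.
\end{proof}

\section{The coupling function inside the liquid region}\label{s:int}

Fix a component $\LL_0$ of $\LL$. All estimates in this section are uniform for $\delta u,\delta v$ in a compact subset of $\LL_0$. Let $\Psi_v$ and $\rho_v$ correspond to $F_v$ in the frame $\cE_*$, and write $u-v=(x,y)$.

\begin{prop}\label{pole}
\emph{(i)} If $u-v$ is bounded, then $K^{-1}(u,v)=K^{-1}_{z(\delta v)}(u,v)+o(1)$.

\emph{(ii)} If $|u-v|$ exceeds a large constant, then $|\cA(v_-)\rho_v(u)|\asymp|u-v|^{-1}$.

\emph{(iii)} If $1\ll|u-v|\ll1/\delta$, then $\pi i(1+z)\,\cA(v_-)\,(x+\gamma y)\,\rho_v(u)\to1$.
\end{prop}

\begin{proof}
We may assume that $\delta v\to q\in\LL_0$. Apply Corollary~\ref{harnack}(i) to the functions $\widetilde F_v$ of Lemma~\ref{Fstar}. The corresponding $\log\widetilde\Psi_v$ has bounded oscillation on every large box whose size is a small multiple of its distance to $v$. The winding number of $\widetilde\Psi_v$ around $v$ is $-1$. Indeed, the four numbers $K(v,u)\widetilde F_v(u)$ are positive, so we may deform them to $1$, and the frame to $(p_j)=(1,i,-1,-i)$. The values of $\widetilde\Psi_v$ are then $1-i,-1-i,-1+i,1+i$. These properties pass to $\Psi_v$, unless $F_v$ vanishes on an annulus around $v$. That is impossible, since $KF=\one_v$ has no finitely supported solution.

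Normalize $\rho_v$ at a scale $1\ll R\ll1/\delta$. By Proposition~\ref{compact}, along a subsequence it converges to a nonvanishing holomorphic function $\varrho$ of $\zeta=x+\gamma y\ne0$. The function $\log(\zeta\varrho)$ is single-valued and is $O(1+|\log|\zeta||)$. So it is constant, and $\varrho=\mathrm{const}/\zeta$. In the same way, every limit at the scale $1/\delta$ is holomorphic and nonvanishing on $\LL_0\setminus\{q\}$, with a simple pole at $q$.

Thus from one dyadic annulus around $v$ to the next, the maximum of $|\Psi_v|$ is multiplied by a factor close to $\frac12$, at all scales between a large constant $R_1$ and a small multiple of $1/\delta$. Let $\mu$ be the maximum of $|\cA(v_-)\Psi_v|$ on $B_{2R_1}$. If $\mu\to\infty$, then a subsequence of $F_v/\mu$ converges to a nonzero solution on the whole lattice whose $\Psi$ tends to $0$ at infinity. This contradicts Lemma~\ref{tiles}(ii). So $\mu$ is bounded, and the same lemma together with~\eqref{Kz} identifies every local limit of $F_v$ with $K_{z(q)}^{-1}(\cdot,v)$. This proves~(i). It also gives, for large $|u-v|$,
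\begin{equation}\label{rough}
c|u-v|^{-5/4}\le|\cA(v_-)\rho_v(u)|\le C|u-v|^{-3/4}.
\end{equation}

To compare distant scales we use a second symmetry. Let $\sigma$ be the translation by $\ee_2$, and let $D=x+\frac y2(\sigma-\sigma^{-1})$, with coordinates centered at $v$. A direct computation on the lattice gives $KD=\big(D+\frac14(\sigma+\sigma^{-1})\big)K$. Hence
\[
W=DF_v+\tfrac14(F_{v+\ee_2}+F_{v-\ee_2})
\]
is a solution everywhere away from the boundary, including near $v$. Far from $v$, the function $F_v$ is locally close to the real part of a plane wave, on which $\frac12(\sigma-\sigma^{-1})$ acts as $\gamma$. By~\eqref{rough} the terms $F_{v\pm\ee_2}$ are negligible. So the function $\rho$ of $W$ satisfies
\begin{equation}\label{W}
\rho_W(u)=(1+o(1))(x+\gamma y)\rho_v(u)\qquad\text{as }|u-v|\to\infty,\ \delta\to0 .
\end{equation}
Normalize $\rho_W$ at the scale $1/\delta$. It is bounded near $v$ by Lemma~\ref{tiles}(ii). So its subsequential limits are holomorphic on $\LL_0$, and the convergence is uniform near $q$. By~\eqref{W} these limits vanish nowhere, not even at $q$. Thus $\rho_W$ is constant up to a factor $1+o(1)$ for $|u-v|\ll1/\delta$, and up to bounded factors on compact sets. By~(i), \eqref{Kz} and~\eqref{W}, the constant is $1/(\pi i(1+z)\cA(v_-))$. This proves~(ii) and~(iii).
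\end{proof}

The reflection $p\mapsto(\frac12,\frac12)-p$ exchanges the colors, transposes $K$ and preserves slopes. So all of the above holds in the second variable. The role of $\cA$ is played by a function $\cB$ on white vertices with $\cB(v+k)/\cB(v)=E_z(-k)+o(1)$.

\begin{prop}\label{sublimit}
After multiplying $\cB$ by positive constants and passing to a subsequence, we have for $\delta u\to p$ and $\delta v\to q\neq p$, locally uniformly in $\LL_0$,
\[
K^{-1}(u,v)=\delta\re\Big[\cA(u)\big(\cB(v)k(p,q)+\overline{\cB(v)}\,\tilde k(p,q)\big)\Big]+o(\delta|\cA(u)\cB(v)|).
\]
Here $k$ is holomorphic in both variables and has a simple pole at $p=q$. The function $\tilde k$ is holomorphic in $p$, antiholomorphic in $q$, and has no pole. If $\res k$ is the residue in the coordinate $(x_p-x_q)+\gamma(p)(y_p-y_q)$, then
\begin{equation}\label{res}
\pi i(1+z)\,\cA(v_-)\cB(v)\res k\to1 .
\end{equation}
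\end{prop}

\begin{proof}
By Proposition~\ref{pole}(ii) and its transpose, the maximum of $|K^{-1}|$ over bounded neighborhoods of $u$ and $v$ is comparable both to $\delta|\cA(u)/\cA(v_-)|$ and to $\delta|\cB(v)/\cB(v')|$, where $v'\sim u$. So we can normalize $\cB$ to have $|\cA(v_-)\cB(v)|\asymp1$ on compact sets. Expand $\delta^{-1}K^{-1}$ in the frames of both variables. The four real coefficients are locally bounded off the diagonal, and Corollary~\ref{harnack}(ii) and Proposition~\ref{compact} apply in each variable. This gives $k$ and $\tilde k$, with at most simple poles. Proposition~\ref{pole}(iii) says that
\[
\pi i(1+z)\,\cA(v_-)\big(\cB(v)\res k+\overline{\cB(v)}\res\tilde k\big)\to1 .
\]
Replacing $v$ by $v+\ee_1$ preserves the first term and multiplies the second by $z/\bar z\ne1$, up to $o(1)$. Hence $\res\tilde k=0$.
\end{proof}

\section{Boundary conditions for the coupling function}\label{s:bdry}

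\subsection{The doubled graph}\label{s:double}
Let $\tau$ act on functions on $\od$, of either color, extended by zero. Put $J=K\tau-\tau K$. For $v$ and $u+\ee_1$ in $\od$,
\[
J(v,u+\ee_1)=K(v,u)\big(\one_{u\in\od}-\one_{v+\ee_1\in\od}\big).
\]
We split $J$ into terms $c_j=\pm1$ at positions $(v_j,u_j)$. Fix $v\in\od$ and a sign $\pm$, and write $v'=v+\ee_1$, $u=v+(-\frac12,\pm\frac12)$, $u'=u+\ee_1$ and $u''=u+2\ee_1$. The terms are listed below. Each comes with an arc from $v_j$ to $u_j$ of the walk around the outer face, which runs alongside the missing vertex. The table gives $c_j$, the product of the weights on the arc, and the direction of the arc; counterclockwise means that the domain is on the left.
\[
\begin{array}{ll@{\qquad}ccc@{\qquad}ccc}
\toprule
&&\multicolumn{3}{c}{\text{sign }-}&\multicolumn{3}{c}{\text{sign }+}\\
\text{condition}&\text{arc}&c_j&\prod K&&c_j&\prod K&\\
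\midrule
u\notin\od,\ u'\in\od& v,\,u'&-1&+1&\text{ccw}&+1&+1&\text{cw}\\
v'\notin\od,\ u'\in\od& v,\,u'&+1&+1&\text{cw}&-1&+1&\text{ccw}\\
u'\notin\od,\ v',u''\in\od& v,\,u'\mp\ee_2,\,v',\,u''&-1&-1&\text{ccw}&-1&+1&\text{cw}\\
v'\notin\od,\ u',u''\in\od& v,\,u',\,v'\pm\ee_2,\,u''&+1&-1&\text{cw}&+1&+1&\text{ccw}\\
\bottomrule
\end{array}
\]
For an arc of the boundary walk, let $s$ be the product of its weights, multiplied by $-1$ for each step from white to black when the arc is traversed counterclockwise. This sign is multiplicative under concatenation. The table shows that
\begin{equation}\label{key}
c_j=s(\text{the arc between $v_j$ and $u_j$})\qquad\text{for every }j .
\end{equation}

Put $\od$ (the \emph{front}) and its mirror image (the \emph{back}) on the two halves of a sphere. For each $j$, join $u_j$ on the back to $v_j$ on the front by an edge of weight $-c_j$. With the back listed first, the weighted adjacency matrix and its inverse are
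\[
\mathbb K=\begin{pmatrix}K&0\\-J&K\end{pmatrix},\qquad
\mathbb K^{-1}=\begin{pmatrix}K^{-1}&0\\TK^{-1}&K^{-1}\end{pmatrix},\qquad T=K^{-1}J .
\]

\begin{lemma}\label{doubled}
This doubled graph is a Kasteleyn graph.
\end{lemma}

\begin{proof}
The first coordinate increases along each arc from $v_j$ to $u_j$. So arcs that share a step of the boundary walk have the same direction. As their lengths are $1$ or $3$, none lies in the interior of another. Hence the terms can be numbered so that both the $v_j$ and the $u_j$ are in weak cyclic order, and the new edges do not cross. The face between the edges $j$ and $j+1$ has sign $-c_jc_{j+1}\,s(u_ju_{j+1})\,s(v_jv_{j+1})$. By~\eqref{key} and multiplicativity, the product of the last two factors is $c_jc_{j+1}$.
\end{proof}

Fix $v$ far from the boundary, and put $v'=v+\ee_1$. Let $\cF=(F_v,F_{v'})$, viewed as a function with values in $\R^2$, and let $V$ be the span of $F_v$ and $F_{v'}$. Note that
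\begin{equation}\label{TF}
T\cF=\tau\cF-(F_{v-\ee_1},F_v).
\end{equation}
For a face $f$ with black vertices $u$ and $u+\ee_j$, put $\omega_f=\det(\cF(u),\cF(u+\ee_j))$. If $\omega_f\ne0$, define real $2\times2$ matrices $M_f$ and $N_f$ by requiring that $\tau\cF=M_f\cF$ and $T\cF=N_f\cF$ at these two vertices.

\begin{lemma}\label{pick}
\emph{(i)} If $f_1,f_2$ are inner horizontal faces with $\omega_{f_1}\omega_{f_2}\ne0$, then $\omega_{f_1}\omega_{f_2}>0$ and $\det(N_{f_1}-N_{f_2})\le0$.

\emph{(ii)} For $F,F'\in V$, the function $TF-F'$ has at most one zero, and $\tau F-F'$ has at most two.

\emph{(iii)} For $F\in V$, the outer face of $\od$ has at most one marked corner.
\end{lemma}

\begin{proof}
(i) On both halves of the doubled graph, add the diagonal $vv'$ and the black diagonal of every horizontal face, with variable weights. Orient the old edges from black to white if their weight is positive, and from white to black otherwise. This extends to a Pfaffian orientation in which all black diagonals on the front point in the same lattice direction. Those on the back point in the opposite direction, because reflection changes the parity of the number of clockwise edges of a triangle. By Kasteleyn's theorem~\cite{Kas}, all terms of the Pfaffian have the same sign.

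Take the coefficient of the product of the two white diagonals and the diagonals of $f_1$ and $f_2$. Up to a fixed nonzero factor, it is the $4\times4$ minor of $\mathbb K^{-1}$ on their ends, ordered by the orientation. If $f_1$ is on the back and $f_2$ on the front, this minor is $-\omega_{f_1}\omega_{f_2}$. If both are on the front, it is $\omega_{f_1}\omega_{f_2}\det(N_{f_1}-N_{f_2})$. The first case with $f_1=f_2$ shows that all these numbers are nonpositive.

(ii) Apply Lemma~\ref{count} in the doubled graph. For the pair $(F,TF-F')$, the set $S$ consists of the two copies of $\{v,v'\}$, and $m=0$. For $(F,\tau F-F')$ it also contains $v-\ee_1$ on the front, by~\eqref{TF}, and $m=1$.

(iii) Apply Lemma~\ref{count} in $\od$ with $S=\{v,v'\}$ and $m=0$.
\end{proof}

\subsection{The uniformizing map}

\begin{prop}\label{riemann}
For each $q\in\LL_0$, the function $\tilde k(\cdot,q)/k(\cdot,q)$ is a holomorphic bijection of $\LL_0$ onto the unit disc, and $k(\cdot,q)$ does not vanish.
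\end{prop}

\begin{proof}
Let $\delta v\to q$, and pass to a subsequence along which $\cB(v)/|\cB(v)|$ converges to some $b$. Put $z_0=z(q)$. After a common normalization, $\rho_v$ and $\rho_{v'}$ converge to $bk+\bar b\tilde k$ and $bk/z_0+\bar b\tilde k/\bar z_0$. These do not vanish, by Proposition~\ref{pole}(ii). Their ratio $r$ is holomorphic on $\LL_0$, and $r(q)=z_0$. It suffices to show that $r$ is a bijection onto $\HH$.

\smallskip
\emph{Step 1: a Schwarz--Pick inequality.}
Where $\im r\ne0$, its sign determines that of $\omega_f$ for small $\delta$. By Lemma~\ref{pick}(i), $\im r\ge0$, and hence $\im r>0$. Away from $q$, the matrices $M_f$ converge to the real matrix $M(p)$ that has the eigenvector $(r(p),1)$ with eigenvalue $z(p)$. By Proposition~\ref{sublimit}, the limit of $\rho_{v-\ee_1}$ is a fixed real combination of those of $\rho_v$ and $\rho_{v'}$. So by~\eqref{TF}, $M_f-N_f$ tends to a constant matrix, and $\det(M(p)-M(p'))\le0$.

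Write $M=\re z+I\im z$, where $I^2=-1$. If $d_\HH$ is the hyperbolic distance, then $\operatorname{tr}(II')=-2\cosh d_\HH(r,r')$. This gives
\[
\det(M-M')=2\im z\,\im z'\,\big(\cosh d_\HH(z,z')-\cosh d_\HH(r,r')\big).
\]
Therefore
\begin{equation}\label{SP}
d_\HH(z(p),z(p'))\le d_\HH(r(p),r(p'))\qquad\text{for all }p,p'\in\LL_0 .
\end{equation}

\smallskip
\emph{Step 2: an energy bound up to the boundary.}
Let $\mathcal M$ be a compact set of real matrices with non-real eigenvalues. Call a pair of vectors \emph{$c$-fat} if $|\det(\xi,\xi')|\ge c(|\xi|^2+|\xi'|^2)>0$. Fix $c$ such that the pairs $(\xi,M\xi)$ and $(\xi,(1-M)^{-1}(1+M)\xi)$ are $2c$-fat for all $\xi\ne0$ and $M\in\mathcal M$. Call a face $f$ \emph{good} if the values of $\cF$ at its black vertices are $c$-fat and $M_f\in\mathcal M$. The face $f+\ee_1$ is then fat too, with a smaller constant.

Let $f$ be good and let $a$ be one of its two white vertices. Call the pair $(f,a)$ \emph{exceptional} if $a$, $a+\ee_1$ or one of their neighbors lies outside $\od$, or if $a\in\{v-\ee_1,v,v'\}$. There are $O(1)$ exceptional pairs. Indeed, a white corner of the outer face whose two black vertices carry a fat pair is marked for a proportion, bounded below, of the directions in $V$. By Lemma~\ref{pick}(iii) there are $O(1)$ such corners. A fat face with a missing white vertex is such a corner. If a white vertex of a fat face is present but misses a neighbor, then by $K\cF=0$ it misses exactly one. The three remaining values are pairwise fat, which again gives such a corner.

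Put $d(f,a)=1$ for exceptional pairs, and otherwise
\[
d(f,a)=\min\Big(1,\ \frac{\max_{u\sim a}|\tau\cF(u)-M_f\cF(u)|}{\max_{u\sim a}|\cF(u)|}\Big).
\]
We claim that, uniformly in $\delta$,
\begin{equation}\label{defect}
\sum d(f,a)^2\le C(\mathcal M).
\end{equation}
For a non-exceptional pair, $\tau\cF-M_f\cF$ satisfies~\eqref{eq} at $a$ and vanishes at the black vertices of $f$. So for one of its two components the four numbers $p_e$ are $(0,0,t,-t)$, with $|t|\ge\frac12d(f,a)\max_{u\sim a}|\cF(u)|$. Subtracting $\xi\cdot\cF$ from this component creates a zero at $a$ for all $\xi\in\R^2$ in a sector of radius $\frac12d(f,a)$, whose opening is bounded below since $f$ is fat. Thus $\tau F_v-F'$ or $\tau F_{v'}-F'$ has a zero at $a$ for all $F'$ in a set of area at least $c'd(f,a)^2$, contained in a fixed bounded part of $V\cong\R^2$. Lemma~\ref{pick}(ii) gives~\eqref{defect}.

If $d(f,a)$ is small, then every face $f'$ of $a$ is $c$-fat and
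\begin{equation}\label{step}
|M_{f'}-M_f|\le Cd(f,a).
\end{equation}
Indeed, let $u=a_-$. Up to relative errors $O(d(f,a))$, we have $\cF(u+\ee_1)=M_f\cF(u)$ and $\cF(u+\ee_1+\ee_2)=M_f\cF(u+\ee_2)$, and then $(1-M_f)\cF(u+\ee_2)=(1+M_f)\cF(u)$ by~\eqref{eq}.

\smallskip
\emph{Step 3: there is no curve that leaves every compact subset of $\LL_0$ while $r$ stays in a compact subset of $\HH$.}
Suppose that there is one, and let $p_0\in\partial\LL_0$ be an accumulation point of it. By~\eqref{SP}, $z$ also stays in a compact subset of $\HH$. So we can take for $\mathcal M$ a neighborhood of the closure of the set of values of $M$ on the curve.

Fix a small $\eps>0$ and radii $\eta_1\ll\eta_2$. By~\eqref{defect} and~\eqref{CL}, there is a box $B_R$ centered near $p_0/\delta$, with $\eta_1\le\delta R\le\eta_2$, such that the sum of $d(f,a)$ over the good faces of $\partial B_R$ is at most $\eps$. This contour meets a fixed compact part of the curve. For small $\delta$ a face at the meeting point is good, and its matrix $M_0$ lies well inside $\mathcal M$. Walk around the contour from there. By~\eqref{step} and induction, all its faces are good, no exceptional pair is met, and $|M_f-M_0|\le C\eps$. So the contour lies in $\od$, and therefore so does $B_R$. Hence $p_0\notin\partial\om$, and we may assume that the disc of radius $2\eta_2$ around $p_0$ lies in $\om\setminus\{q\}$.

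Let $z_1\in\HH$ be the eigenvalue of $M_0$. At each white square along the contour, $F_v$ is the real part of a multiple of $E_{z_1}$, up to a relative error $O(\eps)$. The same is true for a close approximation $\widetilde F_v$ from Lemma~\ref{Fstar}. So its phase $\vartheta_{z_1}$ has oscillation $O(\eps R)$ on the contour, and by Lemma~\ref{tiles}(ii) the function $\widetilde F_v$ is $(z_1,C\eps)$-flat in $B_R$. Iterating Proposition~\ref{improve} as in the proof of Proposition~\ref{wave}, we see that $\widetilde F_v-i\tau\widetilde F_v$ is a frame in $B_{R/2}$. Apply Corollary~\ref{harnack}(i) to $F_*$ in this frame. By Lemma~\ref{tiles}(iii), the numbers of sign changes of $F_*$ and $\widetilde F_v$ on segments in $B_{R/8}$ agree up to $O(1)$. By Proposition~\ref{signs}, $\hh$ satisfies the hypothesis of Proposition~\ref{wave}(i) at $p_0$, with $C\eps$ in place of $\eps$. So $p_0\in\LL$. This is impossible, since $\LL$ is open and $\LL_0$ is one of its components.

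\smallskip
\emph{Step 4: $r$ is bijective.}
By Step~3, $r$ is not constant. If it is not injective, then $r(p)=r(p')$ for some distinct $p,p'\ne q$. By~\eqref{SP}, $M(p)=M(p')$. Let $(a_1,b_1)$ and $(a_2,b_2)$ be the rows of this matrix. The holomorphic functions $zr-a_1r-b_1$ and $z-a_2r-b_2$ vanish at $p$ and $p'$. One of them is not identically zero, since $r$ is not constant. Up to a nonvanishing factor, it is the limit of the function $\rho$ of some $TF-F'$ with $F,F'\in V$. So for small $\delta$ the corresponding $\Psi$ has positive winding number around $0$ on small contours around $p$ and $p'$. After a small generic change of $F'$, the function $TF-F'$ vanishes nowhere near these points, and it has a zero inside each contour. This contradicts Lemma~\ref{pick}(ii).

If $r$ were not onto, take a segment in $r(\LL_0)$ that ends at a point of $\HH\setminus r(\LL_0)$. Its preimage contradicts Step~3.
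\end{proof}

\subsection{Asymptotic values of the coupling function}
Fix a holomorphic bijection $\phi\colon\LL_0\to\HH$. For a complex quantity $a$, write $a^+=a$ and $a^-=\bar a$.

\begin{Th}\label{kernel}
Every sequence $\delta\to0$ has a subsequence along which there are functions $\sA$ and $\sB$, on black and white vertices, with the following properties, locally uniformly in $\LL_0$. First,
\begin{equation}\label{AB}
\frac{\sA(u+n)}{\sA(u)}\to E_z(n),\qquad\frac{\sB(v+n)}{\sB(v)}\to E_z(-n),\qquad\sA(v_-)\sB(v)\to\frac{\partial_x\phi}{\pi i(1+z)}
\end{equation}
for each $n\in\Z^2$. Second, if $\delta u\to p$ and $\delta v\to q\ne p$, then
\[
K^{-1}(u,v)=\frac\delta2\sum_{s,t=\pm}\frac{\sA^s(u)\,\sB^t(v)}{\phi^s(p)-\phi^t(q)}+o(\delta|\sA(u)\sB(v)|).
\]
Moreover, $|K^{-1}(u,v)|\le C|\sA(u)\sB(v)|/|u-v|$ on compact sets, including the diagonal.
\end{Th}

\begin{proof}
Put $\kappa=(\phi(p)-\phi(q))k$ and $\tilde\kappa=(\phi(p)-\overline{\phi(q)})\tilde k$. By Proposition~\ref{riemann}, $\kappa$ does not vanish and $\tilde\kappa/\kappa$ is a unimodular function of $q$ alone. So $\kappa(p,q)/\kappa(p',q)=\tilde\kappa(p,q)/\tilde\kappa(p',q)$ is both holomorphic and antiholomorphic in $q$, and hence does not depend on $q$. Thus $\kappa=a(p)b(q)$ and $\tilde\kappa=a(p)\tilde b(q)$, where $a$, $b$ and $\overline{\tilde b}$ are holomorphic and $|\tilde b|=|b|$. Then $\tilde b$ is a constant unimodular multiple of $\bar b$. Moving a constant phase from $a$ to $b$ and $\tilde b$, we may assume that $\tilde b=\bar b$. Put $\sA=a\cA$ and $\sB=b\cB$. Since $\res k=ab/\partial_x\phi$, the claims follow from Propositions~\ref{wave}, \ref{pole} and~\ref{sublimit}.
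\end{proof}

Together with Proposition~\ref{pole}(i) and~\eqref{det}, this proves Theorem~\ref{main2}.

\section{The height function and the Gaussian Free Field}\label{s:gff}

The limits below do not depend on the subsequence, so we may assume that Theorem~\ref{kernel} applies.

\subsection{Increments of the height function}
A unit step to the right between two faces crosses two edges $e=uv$, of the types $u=v_-$ and $u=v_-+\ee_1$. By~\eqref{AB}, the sum of $\frac12K(e)\sA(u)\sB(v)$ over them tends to $\partial_x\phi/(2\pi i)$. For a step up, the factor $1+z$ is replaced by $z+zw=(1+z)\gamma$, and the limit is $\partial_y\phi/(2\pi i)$. The products $\sA(u)\overline{\sB(v)}$ are bounded, and at each step they are multiplied by $z/\bar z+o(1)$ or $w/\bar w+o(1)$. So they average to zero. This gives the following rule for sums of products of the coupling function, along paths or over regions:
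\begin{equation}\label{rule}
\text{each height increment carries one sign $s$ and contributes the form }\ s\,\frac{d\phi^s}{2\pi i}.
\end{equation}

\begin{lemma}\label{cumulants}
If $\psi\in C_c^\infty(\LL_0)$ and $\int\psi=0$, then all cumulants of $\langle h^\delta,\psi\rangle$ of order $n\ge3$ tend to zero.
\end{lemma}

\begin{proof}
Write $\psi=\partial_x\xi_1+\partial_y\xi_2$ with $\xi_j\in C_c^\infty(\LL_0)$. Inverting the Taylor series of the difference quotients to a high order, we can change $\xi_j$ by $O(\delta)$ so that this holds for difference quotients up to $O(\delta^2)$. The error is negligible, since $h^\delta-\E h^\delta=O(1/\delta)$. Summation by parts turns $\langle h^\delta,\psi\rangle$ into a sum of the $\one_e$ with coefficients $O(\delta)$, plus a constant.

By~\eqref{det}, the $n$th cumulant is a combination of cyclic products $\prod K(e_i)K^{-1}(u_i,v_{i+1})$ over $m\le n$ distinct edges, with coefficients $O(\delta^n)$. Such a product is $O(\prod|u_i-v_{i+1}|^{-1})$. The function $\prod|p_i-p_{i+1}|^{-1}$ is locally integrable for $m\ge3$, and its integral diverges logarithmically for $m=2$. So the terms with $m<n$ tend to zero, and for $m=n$ we may use dominated convergence and~\eqref{rule}. For fixed signs, the limiting integrand contains the factor $\sum\prod_i(a_i-a_{\pi(i)})^{-1}$, where $a_i=\phi^{s_i}(p_i)$ and the sum is over cyclic permutations $\pi$. This factor vanishes (cf.~\cite{K01}): inserting $a_n$ between $a_i$ and $a_j$ in a cycle multiplies the product by $(a_i-a_n)^{-1}-(a_j-a_n)^{-1}$, and these factors sum to zero around the cycle.
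\end{proof}

For an edge $e$, put $H_e(f)=\Cov(\one_e,h^\delta(f))$. This function vanishes on $\partial\od$.

\begin{lemma}\label{maxcov}
Let a contour in $\od$ surround $e$ and its two faces. Then all values of $H_e$ outside the contour, including the boundary value $0$, lie between its minimum and its maximum on the contour.
\end{lemma}

\begin{proof}
By continuity we may give the edges generic positive weights. Delete the edges that belong to no perfect matching. We may assume that $e$ survives, and that its component $\GG_1$ has more than one edge; otherwise $H_e=0$. The components are independent and each has an even number of vertices. So $\GG_1$ is a Kasteleyn graph, and $H_e$ is constant on its faces. Removing any one black and any one white vertex from $\GG_1$ leaves a graph with a perfect matching~\cite[Theorem~4.1.1]{LP}. Hence, for generic weights, no entry of the inverse matrix of $\GG_1$ vanishes.

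The increment of $H_e$ across $e'=u'v'\ne e=uv$ is $\mp K(e)K(e')K^{-1}(u,v')K^{-1}(u',v)$, where the sign depends on the side of the black vertex. For a face of $\GG_1$ not adjacent to $e$, the product of the outgoing increments therefore has the sign of the face, which is $-1$. As their number is even, they take both signs. So from any face there is an increasing path, and also a decreasing path, to a face adjacent to $e$. From outside, such a path has to meet the contour.
\end{proof}

For a function $H$ on the faces of $\od$, put $\|H\|=\frac{\delta^2}2\sum|H(f)|$. Write $C_f=\Cov(h^\delta(\cdot),h^\delta(f))$. By FKG, $C_f\ge0$. We regard functions on faces as step functions of $p=\delta f$, equal to zero outside $\delta\od$, so that $\|\cdot\|$ is the norm of $L^1(\R^2)$.

\begin{lemma}\label{incr}
If $\delta f_j\to q_j\in\LL_0$, then $C_{f_1}-C_{f_2}\to G(\cdot,q_1)-G(\cdot,q_2)$ in $L^1(\R^2)$.
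\end{lemma}

\begin{proof}
Let $e=uv$ be near $q\in\LL_0$. By Theorem~\ref{kernel} and~\eqref{rule}, on compact subsets of $\LL_0\setminus\{q\}$ we have, up to an additive constant,
\[
\delta^{-1}H_e=-\frac{K(e)}2\sum_{s,t=\pm}\sA^s(u)\sB^t(v)\int_{\overline{\phi(p)}}^{\phi(p)}\frac{d\zeta}{2\pi i\,(\phi^s(q)-\zeta)(\zeta-\phi^t(q))}+o(1),
\]
where the path is symmetric in the real axis. The integrals tend to $0$ as $p\to\partial\LL_0$. Apply Lemma~\ref{maxcov} to contours that exhaust $\LL_0$. It shows that the additive constant is $o(1)$, and that $\delta^{-1}H_e$ is uniformly small outside large compact subsets of $\LL_0$. Near $e$ the increments of $H_e$ are $O(|f-e|^{-2})$, so $H_e(f)=O(|f-e|^{-1})$. Thus the formula holds in $L^1(\R^2)$, with the right side extended by zero, locally uniformly in $q$. Sum it over the edges crossed by a path from $f_2$ to $f_1$, and use~\eqref{rule} again.
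\end{proof}

\subsection{The additive constant}
So far we have not excluded a random constant added to the field on $\LL_0$. The next lemma holds in every tileable discrete domain.

\begin{lemma}\label{convex}
Fix a face $f$. For $x\in\frac12\Z$, let $S_x$ be the sum of $C_f$ over the faces with first coordinate $x$. If $|x-x_f|\ge5$, then $S_{x+1}-2S_x+S_{x-1}\ge0$. The same holds for rows.
\end{lemma}

\begin{proof}
Put $D_x=S_x-S_{x-1/2}$. It suffices to prove that $D_{x+1}\ge D_x$ for integer $x$ with $|x-x_f|\ge3$. The half-integer case follows by reflecting the domain, and the case of rows by rotating it.

Consider the edges between the white column $x-\frac12$ and the black column $x$. Let $n_x$ be the number of dimers among them that descend to the right, minus the number that ascend. Each inner face of these two columns borders two such edges. So $n_x$ is a constant plus twice the difference of the two column sums of $h^\delta$, and $\Cov(n_x,h^\delta(f))=2D_x$.

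Tilt the measure by $e^{th^\delta(f)}$, by changing the weights along a vertical dual path from $f$ to the boundary. Call the new matrix $K_t$. Let $\tau_x$ be $\tau$ followed by restriction to the black column $x$, or to the white column $x-\frac12$. The commutator $K_t\tau_x-\tau_xK_t$ does not depend on $t$. In the notation of Section~\ref{s:double}, its entry at $(v,u'')$ is $J(v,u'')\one_{x_v=x-1/2}$. Its entry at $(v,u')$ is
\[
K(v,u)\big(\one_{u\in\od}\one_{x_v=x+1/2}-\one_{v'\in\od}\one_{x_v=x-1/2}\big),
\]
which equals $K(v,u)(\one_{x_v=x+1/2}-\one_{x_v=x-1/2})$ plus some of the terms $c_j$. The product of the commutator with $K_t^{-1}$ has trace zero. Hence
\[
\E_t(n_{x+1}-n_x)+\sum_jc_jK_t^{-1}(u_j,v_j)=0,
\]
where $j$ runs over some of the terms of $J$ located near the column $x$. It remains to show that each summand is nonincreasing in $t$.

Add an edge $e$ from $v_j$ to $u_j$ in the outer face, alongside the arc, with the weight $\pm1$ that gives the new face the sign $-1$. Then $K(e)K_t^{-1}(u_j,v_j)$ is the ratio of the probabilities that $e$ is and is not a dimer. If the arc runs counterclockwise, then $K(e)=-c_j$ by~\eqref{key}. In this case $\one_e$ is an increasing function of the height of the new face relative to the outer one, so by FKG the ratio is nondecreasing in $t$. If the arc runs clockwise, then $K(e)=c_j$, the function $\one_e$ is decreasing, and the ratio is nonincreasing.
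\end{proof}

\begin{prop}\label{cov}
If $\delta f\to q\in\LL_0$, then $C_f\to G(\cdot,q)$ in $L^1(\R^2)$.
\end{prop}

\begin{proof}
Suppose that $\delta|f_1-f_2|\ge\eta$. We claim that, for small $\delta$,
\begin{equation}\label{poincare}
\|C_{f_1}\|\le C(\eta)\,\|C_{f_1}-C_{f_2}\| .
\end{equation}
By symmetry we may assume that the first coordinates of $\delta f_1$ and $\delta f_2$ satisfy $x_2-x_1\ge\eta/2$. Let $\Theta(x)=\frac12(x^2-L^2)$, with $L$ so large that $\Theta<0$ on a neighborhood of all the domains. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ near $x_1$ and to $1$ near $x_2$. Write $\Delta$ for the second difference quotient in $x$ with step $\delta$. Summation by parts and Lemma~\ref{convex} give
\[
\sum C_{f_1}\,\Delta(\chi\Theta)\le0,\qquad\sum C_{f_2}\,\Delta((1-\chi)\Theta)\le0 .
\]
Since $\Delta\Theta=1$, we get $\sum C_{f_1}\le\sum(C_{f_1}-C_{f_2})\,\Delta((1-\chi)\Theta)$. As $C_{f_1}\ge0$, this is~\eqref{poincare}.

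Next we find $\eta>0$ and pairs $q_1,q_2\in\LL_0$ with $|q_1-q_2|>\eta$ for which both $\|G(\cdot,q_j)\|$ are arbitrarily small. Identify $\LL_0$ holomorphically with the unit disc, and let $\mu_t$ be the uniform measure on the circle of radius $t$. The $\mu_t$-average of $G(p,\cdot)$ is at most $\log(1/t)$. So the $\mu_t$-average of $\|G(\cdot,q)\|$ tends to $0$ as $t\to1$. It remains to check that a weak limit of $\mu_t$, as a measure on $\R^2$, is not a point mass. If it were the point mass at $p_0=(x_0,y_0)$, consider
\[
\frac{(x-x_0)+\gamma(y-y_0)}{\gamma+i}.
\]
This function is holomorphic on $\LL_0$ and is bounded by $2|p-p_0|$, so by Cauchy's formula it would vanish identically. But it does not vanish at any $p\ne p_0$.

For such a pair and $\delta f_j\to q_j$, Lemma~\ref{incr} and~\eqref{poincare} show that $\limsup\|C_{f_1}\|$ is arbitrarily small. Now apply Lemma~\ref{incr} to $f$ and $f_1$.
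\end{proof}

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{flat}}

\begin{proof}[Proof of Theorem~\ref{main}]
The statements about $\LL$ are contained in Propositions~\ref{wave} and~\ref{riemann}. Proposition~\ref{cov} applies to any convergent sequence $\delta f$, so the convergence in it is locally uniform in $q$. This gives the convergence of all covariances.

Let $\psi\in C_c^\infty(\LL_0)$. If $\int\psi=0$, the limit is Gaussian by Lemma~\ref{cumulants}. In general, take smooth probability densities $\psi_n\in C_c^\infty(\LL_0)$ that are mixtures of the measures $\mu_t$ with $t>1-\frac1n$. The limiting variance of $\langle h^\delta,\psi_n\rangle$ tends to $0$ as $n\to\infty$. So the claim for $\psi$ follows from the claim for $\psi-\psi_n\int\psi$.

It remains to show that different components are independent in the limit. Every test function is a difference of nonnegative ones. Let $Y_i$ and $Y'_j$ be pairings of $h^\delta$ with nonnegative test functions supported in two disjoint families of components. They are increasing functions of the heights. If $a$ and $b$ are $1$-Lipschitz, then FKG applied to $\sum Y_i\pm a(Y)$ and $\sum Y'_j\pm b(Y')$ gives, as in~\cite{N},
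\[
|\Cov(a(Y),b(Y'))|\le\sum_{i,j}\Cov(Y_i,Y'_j).
\]
The right side tends to $0$ by Proposition~\ref{cov}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flat}]
Take a polygon $Q$ as in the proof of Lemma~\ref{LD}. On $\partial Q$ we have $|\delta h^\delta|\le C\eta$ for small $\delta$. By Jensen's inequality, the entropy maximizer with zero boundary values is $0$. Monotonicity and Theorem~\ref{VP} give $|\delta\E h^\delta|\le C\eta$ in $Q$. As $\eta$ is arbitrary, the limit shape exists and equals $0$. Then $\LL=\om$ and $z=\gamma=i$.
\end{proof}

\end{document}
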